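\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algpseudocode}
\usepackage[toc,page]{appendix}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\re}{Re}
\newcommand{\bA}{\bm{A}}\newcommand{\bB}{\bm{B}}\newcommand{\bC}{\bm{C}}
\newcommand{\bD}{\bm{D}}\newcommand{\bE}{\bm{E}}\newcommand{\bF}{\bm{F}}
\newcommand{\bG}{\bm{G}}\newcommand{\bH}{\bm{H}}\newcommand{\bI}{\bm{I}}
\newcommand{\bJ}{\bm{J}}\newcommand{\bL}{\bm{L}}\newcommand{\bM}{\bm{M}}
\newcommand{\bN}{\bm{N}}\newcommand{\bP}{\bm{P}}\newcommand{\bQ}{\bm{Q}}
\newcommand{\bR}{\bm{R}}\newcommand{\bU}{\bm{U}}\newcommand{\bV}{\bm{V}}
\newcommand{\bW}{\bm{W}}\newcommand{\bX}{\bm{X}}\newcommand{\bY}{\bm{Y}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\hA}{\widehat{\bm{A}}}\newcommand{\hH}{\widehat{\bm{H}}}
\newcommand{\hF}{\widehat{\bm{F}}}
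\newcommand{\blam}{\bar{\lambda}}\newcommand{\bLam}{\bar{\bm{\Lambda}}}
\newcommand{\Ot}{\widetilde{O}}\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setting}{Setting}[section]

\title{Randomized approximation of monotone \\ matrix functions in input-sparsity time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of approximating $f(\bA)$ for a sparse symmetric positive semi-definite matrix $\bA$ and an operator monotone function $f$. Low-rank methods are fast when the eigenvalues of $f(\bA)$ decay quickly, and polynomial methods are fast when $\bA$ is well conditioned. We present and analyze funDiag, a method that needs neither property. It adds to $\bA$ a diagonal matrix that hardly changes $f(\bA)$, but after which all shifted linear systems can be solved in nearly linear time by recursive sampling of principal submatrices. For every $\bA$, we obtain an approximation of $\bA^{1/2}$ that has relative error $\eps$ in every unitarily invariant norm and can be constructed and applied with $\Ot(\nnz(\bA)/\eps)$ operations, where $\Ot$ hides logarithmic factors. Similar bounds hold for every operator monotone function that grows at least like $x^{\beta}$ for some $\beta>1/4$, and for Gram matrices given by a sparse factor. As a consequence, the nuclear norm of an arbitrary matrix $\bX$ can be approximated to relative error $\eps$ with $\Ot(\nnz(\bX)/\eps^2)$ operations, and all unitarily invariant norms of $\bX$ can be approximated simultaneously with $\Ot(\nnz(\bX)/\eps^4)$ operations. Previous bounds for the nuclear norm were nearly linear only for dense or very rectangular matrices.
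\end{abstract}

\section{Introduction}

Functions of a symmetric positive semi-definite (SPSD) matrix $\bA\in\mathbb{R}^{n\times n}$ are needed for sampling from Gaussian distributions~\cite{pleiss}, for evaluating log-determinants and effective dimensions in statistical learning~\cite{alaoui,ubaru}, and for computing the nuclear norm~\cite{mnsuw}. In each of these examples the function $f$ is \emph{operator monotone}: $\bB\succeq\bC\succeq\bm 0$ implies $f(\bB)\succeq f(\bC)$. Diagonalizing $\bA$ is too expensive for large $n$. Ideally, working with $f(\bA)$ would cost little more than reading the $\nnz(\bA)$ nonzero entries of $\bA$.

Persson and Kressner~\cite{pk} proposed to approximate $f(\bA)$ by $f(\hA)$, where $\hA$ is a Nystr\"om approximation of $\bA$. Their method, funNystr\"om, uses only a few matrix-vector products (mvps) with $\bA$ and comes close to the best approximation of the same rank. The idea has since been extended to other low-rank approximations~\cite{pmm}, to concave functions~\cite{cs}, and to improved trace estimators~\cite{flex}. These approximations are limited by their rank. If $\bA$ has eigenvalues $\lambda_j=j^{-2}$, then approximating $\bA^{1/2}$ to relative error $\eps$ in the nuclear norm requires a rank of order $n^{1-\eps}$. The Lanczos method has no such limitation, but it is slowed down by the singularity of $f$ at zero. Combining deflation with polynomial approximation leads to about $\sqrt n$ mvps for estimating $\tr(\bA^{1/2})$; see~\cite{mnsuw}.

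Faster methods are known when the entries of the matrix are accessible. The benchmark problem is to approximate the nuclear norm $\|\bX\|_*=\tr((\bX^T\bX)^{1/2})$ of an $n\times n$ matrix $\bX$ to a fixed relative error. Musco, Netrapalli, Sidford, Ubaru, and Woodruff~\cite{mnsuw} solve it with $\Ot(\nnz(\bX)\sqrt n+n^2)$ operations, and with $\Ot(\nnz(\bX)n^{1/3}+n\sqrt{\nnz(\bX)})$ operations if no row is much denser than the average row. Derezi\'nski, Musco, and Yang~\cite{dmy} obtain $\Ot(n^{2.11})$ operations. Derezi\'nski and Sidford~\cite{ds} reach $\Ot(n^2)$, which is nearly optimal for dense matrices. For a matrix with $O(n)$ nonzero entries, the best of these bounds is $\Ot(n^{3/2})$ with uniformly sparse rows and $\Ot(n^2)$ in general.

We keep the principle of applying $f$ to a simpler matrix $\hA$, but we take $\hA=\bA+\bD$ with a diagonal matrix $\bD$. The following lemma shows how large $\bD$ may be. Given the eigenvalues $\lambda_1\ge\cdots\ge\lambda_n\ge0$ of $\bA$ and $\alpha>0$, define the power means
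\begin{equation}\label{eq:means}
 \blam_k=\Big(\frac1k\sum_{l=1}^k\lambda_l^{\alpha}\Big)^{1/\alpha},\qquad \bLam=\diag(\blam_1,\ldots,\blam_n).
\end{equation}
They satisfy $\blam_1\ge\cdots\ge\blam_n$ and $\blam_k\ge\lambda_k$. Throughout, $\|\cdot\|$ denotes an arbitrary unitarily invariant norm, $\|\cdot\|_2$ the operator norm, and $\|\cdot\|_{(k)}$ the sum of the $k$ largest singular values. By Fan's dominance theorem~\cite[Theorem IV.2.2]{bhatia}, $\|\bB\|\le\|\bC\|$ holds for all unitarily invariant norms if $\|\bB\|_{(k)}\le\|\bC\|_{(k)}$ for all $k$. We also use Ando's inequality~\cite[Theorem 1]{ando}: for operator monotone $f:[0,\infty)\to[0,\infty)$ and SPSD $\bB,\bE$,
\begin{equation}\label{eq:ando}
 \|f(\bB+\bE)-f(\bB)\|\le\|f(\bE)\|.
\end{equation}

\begin{lemma}\label{lem:hardy}
Let $0<\alpha<\beta$ and $0<\gamma\le2^{-1/\alpha}$. Let $f:[0,\infty)\to[0,\infty)$ satisfy $f(0)=0$ and suppose that $f(x)/x^\beta$ is nondecreasing. Then
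\[
 \|f(\gamma\bLam)\|\le c\,\gamma^\beta\|f(\bA)\|,\qquad c=\Big(\frac{2\beta}{\beta-\alpha}\Big)^{\beta/\alpha}.
\]
If $f$ is also operator monotone and $\bD$ is SPSD with $k$th largest eigenvalue at most $\gamma\blam_k$ for all $k$, then $\|f(\bA+\bD)-f(\bA)\|\le c\,\gamma^\beta\|f(\bA)\|$.
\end{lemma}
\begin{proof}
We may assume $\bA\neq\bm0$. Set $\phi(u)=f(u^{1/\alpha})^{\alpha/\beta}$, so that $\phi(u)/u$ is nondecreasing. Among $\lambda_1^\alpha,\ldots,\lambda_k^\alpha$, the numbers that are at least $\blam_k^\alpha/2$ have sum at least $k\blam_k^\alpha/2$. Hence $\phi(\blam_k^\alpha/2)\le k^{-1}\sum_{l\le k}\phi(\lambda_l^\alpha)$, and
\[
 f(\gamma\blam_k)\le(2^{1/\alpha}\gamma)^\beta f(2^{-1/\alpha}\blam_k)\le(2^{1/\alpha}\gamma)^\beta\Big(\frac1k\sum_{l\le k}f(\lambda_l)^{\alpha/\beta}\Big)^{\beta/\alpha}.
\]
Hardy's inequality~\cite[Theorem 326]{hlp} states that $\sum_{k\le h}(k^{-1}\sum_{l\le k}a_l)^q\le(\frac{q}{q-1})^q\sum_{k\le h}a_k^q$ for $a_l\ge0$ and $q>1$. With $q=\beta/\alpha$ it gives the first claim for every norm $\|\cdot\|_{(h)}$, and thus for $\|\cdot\|$. The second claim follows from~\eqref{eq:ando}.
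\end{proof}

The perturbations allowed by Lemma~\ref{lem:hardy} are too small to make $\bA+\bD$ well conditioned. We will show that one of them nevertheless makes linear systems cheap. The following applications benefit from this.

\subsubsection*{Matrix square root}
If $\bm g\sim N(\bm0,\bI)$, then $\bA^{1/2}\bm g\sim N(\bm0,\bA)$. An approximation $\bF$ of $\bA^{1/2}$ with relative error $\eps$ in the Frobenius norm satisfies $\mathbb E\|\bA^{1/2}\bm g-\bF\bm g\|_2^2\le\eps^2\tr(\bA)$. An approximation in the nuclear norm also controls the trace and the diagonal of $\bA^{1/2}$.

\subsubsection*{Matrix norms}
For $\bA=\bX^T\bX$, the trace of $\bA^{p/2}$ is the $p$th power of the Schatten-$p$ norm of $\bX$, and $p=1$ gives the nuclear norm. The matrix $\bX^T\bX$ can be dense when $\bX$ is sparse, so it must not be formed.

\subsubsection*{Matrix logarithm and effective dimension}
The functions $\log(1+x)$ and $x/(x+1)$ grow too slowly for Lemma~\ref{lem:hardy}. For their traces we obtain bounds in which the largest eigenvalue of $\bA$ is replaced by a power mean of all eigenvalues.

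\subsection{Contributions}

We present funDiag, a randomized method for approximating $f(\bA)$ that makes no assumption on the spectrum or the sparsity pattern of the input. Its error bound, Theorem~\ref{thm:main}, holds for all continuous operator monotone $f$ with $f(0)=0$. It has the following consequences, where $\Ot$ hides powers of $\log(n/\eps)$ and zero rows and columns are assumed to have been removed.
\begin{itemize}
 \item If $f(x)/x^\beta$ is nondecreasing for some $\beta>1/4$, then we obtain $\bF$ with $\|f(\bA)-\bF\|\le\eps\|f(\bA)\|$ in all unitarily invariant norms. Constructing $\bF$ and applying it to a vector takes $\Ot(\nnz(\bA)\eps^{-1/(2\beta)})$ operations. A similar result holds for $\bA=\bX^T\bX$ with $\nnz(\bX)$ in place of $\nnz(\bA)$; see Corollary~\ref{cor:relative}.
 \item The nuclear norm of any matrix $\bX$ can be approximated to relative error $\eps$ with $\Ot(\nnz(\bX)/\eps^2)$ operations. For the Schatten-$p$ norm with $1/2<p\le1$, the cost is $\Ot(\nnz(\bX)\eps^{-1-1/p})$; see Theorem~\ref{thm:trace}.
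 \item With $\Ot(\nnz(\bX)/\eps^4)$ operations one can compute a diagonal matrix that has the same norm as $\bX$, up to a factor $1\pm\eps$, in every unitarily invariant norm; see Theorem~\ref{thm:allnorms}.
\end{itemize}
To our knowledge, no nearly linear bound was previously known for the nuclear norm of a general sparse matrix, even for constant $\eps$.

The closest earlier work is~\cite{ds}. From it we take the idea of a recursion through smaller and smaller matrices with increasing shifts, linked by the Woodbury formula; the thresholds $\beta>1/4$ and $p>1/2$ also appear there. That recursion uses oblivious sketches, which reduce the dimension but need not reduce the number of nonzero entries. We use uniformly sampled principal submatrices instead. The main new ingredient is a diagonal perturbation that obeys the bound of Lemma~\ref{lem:hardy} and makes such sampling valid at all levels of the recursion and for all shifts. Reweighting rows to make uniform sampling work is an idea of Cohen et al.~\cite{cohen}, and the gradual reduction of a regularization parameter appears in~\cite{kapralov}. We estimate leverage scores by random projection as in~\cite{ss}, and Section~\ref{sec:allnorms} follows the histogram approach of~\cite{mnsuw}.

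Our results are operation counts in exact arithmetic. The hidden logarithmic factors are large, and we report no numerical experiments.

\section{funDiag: Diagonal regularization of matrix functions}\label{sec:method}

We treat two forms of input, labeled by $\nu\in\{1,2\}$. In both we store a sparse symmetric matrix $\bH$, and $\bA=\bH^\nu$. For $\nu=1$ the matrix $\bH=\bA$ is SPSD. For $\nu=2$ it may be indefinite, and $\bH^2$ is never formed. Gram matrices are covered by $\nu=2$ and
\begin{equation}\label{eq:dilation}
 \bH=\begin{bmatrix}\bm0&\bX\\ \bX^T&\bm0\end{bmatrix},\qquad \bA=\diag(\bX\bX^T,\bX^T\bX).
\end{equation}
Given a positive diagonal matrix $\bD$, we set $\hA=\hH^\nu$, where
\[
 \hH=\bH+\bD\quad(\nu=1),\qquad
 \hH=\begin{bmatrix}\bH&\bD^{1/2}\\ \bD^{1/2}&\bm0\end{bmatrix}\quad(\nu=2).
\]

The function $f(\hA)$ will be assembled from the resolvents $r(\hA+r\bI)^{-1}$, $r>0$. Let $\zeta=1$ for $\nu=1$ and $\zeta=\iu$ for $\nu=2$. For a real symmetric matrix $\bB$, which is SPSD if $\nu=1$, we have
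\begin{equation}\label{eq:realpart}
 (\bB^\nu+\bI)^{-1}=\re\big(\zeta(\bB+\zeta\bI)^{-1}\big).
\end{equation}
For $r>0$ and diagonal $\bW\succeq r\bI$, define the scaled matrix
\[
 \bB(\bW,r)=r^{(\nu-1)/2}\,\bW^{-1/2}\bH\bW^{-1/2},
\]
which has the sparsity pattern of $\bH$. With $\bW=\bD+r\bI$ and $\bB=\bB(\bW,r)$, it holds that
\begin{equation}\label{eq:resolvent}
 r(\hA+r\bI)^{-1}=\begin{cases}
 \bV(\bB+\bI)^{-1}\bV^T,&\nu=1,\\
 \diag(\bm0,\bI)+\re\big(\iu\bV(\bB+\iu\bI)^{-1}\bV^T\big),&\nu=2,
 \end{cases}
\end{equation}
where $\bV=\sqrt r\,\bW^{-1/2}$ for $\nu=1$ and $\bV=\big[\sqrt r\,\bI,\ \iu\bD^{1/2}\big]^T\bW^{-1/2}$ for $\nu=2$. In both cases $\|\bV\|_2\le1$. To verify~\eqref{eq:resolvent} for $\nu=2$, apply~\eqref{eq:realpart} to $\hH/\sqrt r$ and use block inversion. The Schur complement of the second diagonal block of $\hH+\iu\sqrt r\,\bI$ is $\bH+\iu\bW/\sqrt r=r^{-1/2}\bW^{1/2}(\bB+\iu\bI)\bW^{1/2}$.

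It remains to choose $\bD$ so that systems with $\bB+\zeta\bI$ are easy to solve. For SPSD $\bC$ and $s>0$, consider the ridge leverage scores~\cite{alaoui} and a squared variant,
\[
 \tau_i(\bC,s)=\big[\bC(\bC+s\bI)^{-1}\big]_{ii},\qquad u_i(\bC,s)=\big\|\bC(\bC+s\bI)^{-1}\bm e_i\big\|_2^2 .
\]
Fix $\alpha\in(1/4,1/2)$. We call $\bC$ \emph{$\kappa$-flat} if
\[
 \tau_i(\bC,s)\le(\kappa/s)^\alpha\quad\text{for all $i$ and all $s>0$.}
\]
Suppose that $\bB^\nu$ is flat. Multiplying the shift $s$ by $K$ then allows us to keep only a random fraction $K^{-\alpha}$ of the indices, and hence a fraction $K^{-2\alpha}$ of the off-diagonal entries. Undoing the change of shift takes about $\sqrt K$ iterations. Since $2\alpha>1/2$, the recursion has geometrically decreasing cost.

Algorithm~\ref{alg:fundiag} starts from a large multiple of the identity and repeatedly halves the diagonal entries. An entry is frozen as soon as halving it could destroy flatness.

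\begin{algorithm}
\caption{funDiag (construction of $\bD$)}\label{alg:fundiag}
\textbf{input:} Symmetric $\bH\in\mathbb R^{n\times n}$ with $\bA=\bH^\nu$ SPSD. Parameters $\alpha$ and $\gamma$.\\
\textbf{output:} Positive diagonal matrix $\bD$.
\begin{algorithmic}[1]
 \State Set $\mu=512^{1/\alpha}/\gamma$ and $\kappa_0=20^{1/\alpha}\mu$.
 \State Set $\mathcal S=\{\mu,2\mu,4\mu,\ldots,s_{\max}\}$, ending at the first term $\ge(16\kappa_0n^4)^2$.
 \State Set $r=\tr(\bA)$, $\bW=r\bI$, and $\mathcal I=\{1,\ldots,n\}$.
 \While{$r>\tr(\bA)/(\mu n^5)$}
 \State Compute estimates $\widetilde u_i(s)$ of $u_i(\bB(\bW,r)^\nu,s)$ for $i\in\mathcal I$, $s\in\mathcal S$.\label{line:estimate}
 \State Remove from $\mathcal I$ every $i$ with $\widetilde u_i(s)>(\mu/s)^\alpha$ for some $s\in\mathcal S$.
 \State Replace $r$ by $r/2$ and set $\bW_{ii}=r$ for $i\in\mathcal I$.
 \EndWhile
 \State \textbf{return} $\bD=\bW$.
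\end{algorithmic}
\end{algorithm}

Two comments complete the description of the method.
\begin{itemize}
 \item Line~\ref{line:estimate} uses the solver of Section~\ref{sec:solver}, which is fast because the current matrix is flat. The estimates only need to satisfy
 \begin{equation}\label{eq:estimates}
  u_i/2-\theta\le\widetilde u_i\le2u_i+\theta,\qquad\theta=\tfrac12(\mu/s_{\max})^\alpha .
 \end{equation}
 \item The matrix $\bD$ does not depend on $f$. Given $f$, funDiag evaluates the rational approximation~\eqref{eq:rational} of $f(\hA)$ by means of~\eqref{eq:resolvent}, and returns its leading $n\times n$ block as an implicit matrix $\bF$.
\end{itemize}

\section{Error and cost bounds for operator monotone functions}

We first analyze linear systems with flat matrices, then Algorithm~\ref{alg:fundiag}, and finally the approximation of $f(\bA)$. The notation is collected below.

\begin{setting}\label{setting}
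Let $\nu\in\{1,2\}$, let $\bH\in\mathbb R^{n\times n}$ be symmetric and nonzero, and suppose that $\bA=\bH^\nu$ is SPSD. Moreover, let
\begin{itemize}
 \item $m=n+\nnz(\bH)$;
 \item $\alpha\in(1/4,1/2)$ be fixed, and $\blam_k$, $\bLam$ be as in~\eqref{eq:means};
 \item $\gamma,\delta\in(0,1/2]$ be the regularization level and the failure probability;
 \item $f:[0,\infty)\to[0,\infty)$ be continuous and operator monotone with $f(0)=0$.
\end{itemize}
\end{setting}

\noindent We adopt the following conventions.
\begin{itemize}
 \item Arithmetic operations, comparisons, elementary functions of scalars, and drawing a Gaussian or Bernoulli variable have unit cost. The notation $\Ot$ hides a power of the logarithm of $m$ and of the reciprocals of the accuracy parameters, including $\delta$. Constants and exponents may depend on $\alpha$, and on $\beta$ or $p$ where these occur.
 \item An \emph{implicit matrix} is a fixed sequence of additions and multiplications by scalars that is applied to an input vector. By the transposition principle~\cite[Chapter 13]{bcs}, its transpose can be applied at the same cost, up to a constant factor and a term linear in the dimension.
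 \item The function $f$ is concave and has a L\"owner representation~\cite[Section V.4]{bhatia}
 \begin{equation}\label{eq:loewner}
  f(x)=bx+\int_{(0,\infty)}\frac{x}{x+s}\,d\omega(s)
 \end{equation}
 with $b\ge0$ and a positive measure $\omega$. We assume that $f$ is given in a form that provides, at polylogarithmic cost, its values and the numbers
 \[
  c_{a,l}=\int_{(a/2,a]}(1-s/a)^l\,d\omega(s),\qquad b_a=b+\int_{(a,\infty)}\frac{d\omega(s)}s .
 \]
 These have closed forms for $x^\beta$, where $d\omega=\pi^{-1}\sin(\pi\beta)s^{\beta-1}ds$, and also for $\log(1+x)$ and $x/(x+1)$.
\end{itemize}

\subsection{General results}

\begin{lemma}\label{lem:sandwich}
If $\bY$ is symmetric and $-\bV\preceq\bY\preceq\bU$ with SPSD $\bU,\bV$, then $\|\bY\|\le\|\bU\|+\|\bV\|$.
\end{lemma}
\begin{proof}
By Weyl's monotonicity theorem, the ordered eigenvalues of the positive and negative parts of $\bY$ are bounded by those of $\bU$ and $\bV$, respectively.
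\end{proof}

\begin{lemma}\label{lem:scores}
Let $\bC\in\mathbb R^{n\times n}$ be SPSD.
\begin{enumerate}
 \item[(i)] The score $u_i(\bC,s)$ is nonincreasing in $s$, and
 \[ u_i(\bC,s)\le\tau_i(\bC,s)=\frac1s\int_0^su_i(\bC,y)\,dy. \]
 \item[(ii)] If $\|\bC\|_2\le1$, then $\bC$ is $1$-flat. If $\bC$ is $\kappa$-flat, then $\|\bC\|_2\le16\kappa n^4$, and $\bC/s$ is $(\kappa/s)$-flat.
 \item[(iii)] If $\bC=\bB^\nu$ is $\kappa$-flat for a symmetric $\bB$, then $|\bB|=(\bB^2)^{1/2}$ satisfies
 \[ \tau_i(|\bB|,s^{1/\nu})\le\frac2{1-2\alpha}(\kappa/s)^\alpha. \]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) This follows from the scalar identity $\frac x{x+s}=\frac1s\int_0^s(\frac x{x+y})^2dy$.

(ii) If $\|\bC\|_2\le1$, then $\tau_i\le\min\{1,1/s\}\le s^{-\alpha}$. If $\bC\ne\bm0$ is $\kappa$-flat, summing the scores at $s=\|\bC\|_2$ gives $1/2\le n(\kappa/\|\bC\|_2)^\alpha$, and $1/\alpha<4$. The last statement is immediate.

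(iii) Only $\nu=2$ needs a proof. For $x\ge0$ and $t=\sqrt s$ we have
\[
 \frac x{x+t}\le\frac{\min\{x,t\}}t\le\frac2t\int_0^t\frac{x^2}{x^2+y^2}\,dy .
\]
Hence $\tau_i(|\bB|,t)\le\frac2t\int_0^t(\kappa/y^2)^\alpha dy$, which is the stated bound.
\end{proof}

The next lemma describes how the scores react to a change of the weights. We write
\[
 \bB(\bW,r)^\nu=\bW^{-1/2}\bA(\bW,r)\bW^{-1/2},\qquad
 \bA(\bW,r)=\begin{cases}\bA,&\nu=1,\\ \bH(r\bW^{-1})\bH,&\nu=2,\end{cases}
\]
and note that $\bA(\bW,r)\preceq\bA$ because $\bW\succeq r\bI$.

\begin{lemma}\label{lem:compare}
Let $a\ge1$, $\bW'\preceq a\bW$, and $r'(\bW')^{-1}\preceq ar\bW^{-1}$. Then, for all $i$ and $s$,
\[
 \tau_i\big(\bB(\bW',r')^\nu,s\big)\le a\,\frac{\bW_{ii}}{\bW'_{ii}}\,\tau_i\big(\bB(\bW,r)^\nu,s\big).
\]
\end{lemma}
\begin{proof}
For SPSD $\bC$, the minimum of $\bm y^T\bC\bm y+s\|\bm x-\bm y\|_2^2$ over $\bm y$ is $s\,\bm x^T\bC(\bC+s\bI)^{-1}\bm x$. Taking $\bm x=\bW^{1/2}\bm e_i$ and rescaling $\bm y$ gives
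\[
 s\bW_{ii}\,\tau_i\big(\bB(\bW,r)^\nu,s\big)=\min_{\bm y}\big\{\bm y^T\bA(\bW,r)\bm y+s(\bm e_i-\bm y)^T\bW(\bm e_i-\bm y)\big\}.
\]
Passing from $(\bW,r)$ to $(\bW',r')$ increases both quadratic forms by at most the factor $a$.
\end{proof}

\subsection{Linear systems with flat matrices}\label{sec:solver}

\begin{theorem}\label{thm:solver}
Let $\bB\in\mathbb R^{n\times n}$ be symmetric with $n+\nnz(\bB)\le m$. Suppose that $\bB^\nu$ is SPSD and $\kappa$-flat for a given $\kappa\ge1$. With $\Ot(m)$ operations one can construct an implicit matrix $\bZ$ that can be applied with $\Ot(m\sqrt\kappa)$ operations and satisfies
\[
 \|\bZ-(\bB+\zeta\bI)^{-1}\|_2\le\delta
\]
with probability at least $1-\delta$. Here $\Ot$ hides a power of $\ell=\log(m\kappa/\delta)$.
\end{theorem}

\subsubsection{Structural bound}

Let $K,s_0\ge2$ and let $\{1,\ldots,n\}=S_0\supseteq S_1\supseteq\cdots$ be index sets. Define
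\[
 s_j=K^js_0,\qquad z_j=\zeta s_j^{1/\nu},\qquad\rho_j=K^{-\alpha j},\qquad\bB_j=\rho_j^{-1}\bB(S_j,S_j),
\]
where $\bB(S_j,S_j)$ denotes a principal submatrix. With the scaled selection matrix $\bE_j=K^{\alpha/2}\bI(S_j,S_{j+1})$ we have $\bB_{j+1}=\bE_j^T\bB_j\bE_j$. Note that $\|z_j(\bM+z_j\bI)^{-1}\|_2\le1$ for every symmetric $\bM$ that is SPSD if $\nu=1$. We precondition $\bB_j+z_{j+1}\bI$ with
\begin{equation}\label{eq:precond}
 \bP_j=(\bE_j\bE_j^T\bB_j+z_{j+1}\bI)^{-1}=z_{j+1}^{-1}\big(\bI-\bE_j(\bB_{j+1}+z_{j+1}\bI)^{-1}\bE_j^T\bB_j\big).
\end{equation}
Applying $\bP_j$ takes one mvp with $\bB_j$ and one solve on the next level.

For the analysis only, write $\bB=\bL\bJ\bL$ with $\bL=|\bB|^{1/2}$ and $\bJ=\operatorname{sign}(\bB)$, where $\operatorname{sign}(0)=1$. Set
\[
 \bL_j=\rho_j^{-1/2}\bL(S_j,:),\qquad\bG_j=\bL_j^T\bL_j,\qquad\bR_j=(|\bB|+|z_j|\bI)^{1/2}.
\]
Then $\bB_j=\bL_j\bJ\bL_j^T$ and $\bG_0=|\bB|$. All we need from the sets $S_j$ for convergence is
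\begin{equation}\label{eq:goodsample}
 \big\|\bR_j^{-1}(\bG_j-|\bB|)\bR_j^{-1}\big\|_2\le1/8 .
\end{equation}

\begin{lemma}\label{lem:inner}
If~\eqref{eq:goodsample} holds for $j$ and $j+1$, then $\bQ_j=\bI-\bP_j(\bB_j+z_{j+1}\bI)$ satisfies $\|\bQ_j^k\|_2\le M2^{-k}$ for all $k\ge0$. Here $M\ge1$ is bounded by a fixed polynomial in $\|\bB\|_2$ and $\rho_{j+1}^{-1}$.
\end{lemma}
\begin{proof}
Abbreviate $z=z_{j+1}$ and $\bR=\bR_{j+1}$. We have $\bQ_j=\bP_j(\bE_j\bE_j^T-\bI)\bB_j=\bU\bL_j^T$ with $\bU=\bP_j(\bE_j\bE_j^T-\bI)\bL_j\bJ$. Therefore $\bQ_j^k=\bU(\bL_j^T\bU)^{k-1}\bL_j^T$ for $k\ge1$.

The matrix $\bR^{-1}(|\bB|+z\bJ)\bR^{-1}$ is normal. Its eigenvalues have the form $(x+z)/(x+z)$ if $\nu=1$ and $(x\pm z)/(x+|z|)$ if $\nu=2$, with $x\ge0$. Their modulus is at least $1/\sqrt2$. By~\eqref{eq:goodsample}, the smallest singular value of $\bR^{-1}(\bG_{j+1}+z\bJ)\bR^{-1}$ is at least $1/\sqrt2-1/8$. Since $\|\bR^{-1}\bR_j\|_2\le1$, we also have $\|\bR^{-1}(\bG_{j+1}-\bG_j)\bR^{-1}\|_2\le1/4$. Hence
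\[
 \bN=\big(\bR^{-1}(\bG_{j+1}+z\bJ)\bR^{-1}\big)^{-1}\bR^{-1}(\bG_{j+1}-\bG_j)\bR^{-1}
\]
satisfies $\|\bN\|_2<1/2$.

From $\bL_j^T\bE_j\bE_j^T\bL_j=\bG_{j+1}$ we get $\bL_j^T\bP_j^{-1}=(\bG_{j+1}+z\bJ)\bJ\bL_j^T$. It follows that
\[
 \bL_j^T\bU=\bJ(\bG_{j+1}+z\bJ)^{-1}(\bG_{j+1}-\bG_j)\bJ=(\bR\bJ)^{-1}\bN(\bR\bJ).
\]
The claim holds with $M=1+2\|\bU\|_2\|\bL_j\|_2\|\bR\|_2\|\bR^{-1}\|_2$. Using~\eqref{eq:precond} and $|z|\ge1$, each factor is polynomially bounded.
\end{proof}

The second ingredient reduces the shift. It is a version of the Richardson and Chebyshev iterations with inexact solves, and is proved in Appendix~\ref{app:shift}.

\begin{lemma}\label{lem:shift}
Let $\bM$ be symmetric, and SPSD if $\nu=1$. Let $z=\zeta s^{1/\nu}$ and $z'=\zeta(qs)^{1/\nu}$ with $s>0$, $q\ge2$, and let $\xi\in(0,1/2]$. There are a polynomial $\varphi$ of degree $d=O(\sqrt q\log(1/\xi))$ and an absolute constant $c>0$ such that
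\[
 \|\widetilde\bY-z'(\bM+z'\bI)^{-1}\|_2\le c\,\xi/d^4\quad\Longrightarrow\quad\|\varphi(\widetilde\bY)-z(\bM+z\bI)^{-1}\|_2\le\xi .
\]
Applying $\varphi(\widetilde\bY)$ takes $O(d)$ mvps with $\widetilde\bY$ and $O(d)$ vector operations.
\end{lemma}

\subsubsection{Probabilistic bounds}

We use the matrix Bernstein inequality~\cite[Theorem 1.4]{tropp}. If $\bY_i$ are independent, centered, symmetric $n\times n$ matrices with $\|\bY_i\|_2\le v$ and $\|\sum_i\mathbb E\bY_i^2\|_2\le v$, then
\begin{equation}\label{eq:bernstein}
 \mathbb P\Big(\Big\|\sum_i\bY_i\Big\|_2\ge t\Big)\le2n\exp\Big(-\frac{t^2}{2v(1+t/3)}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Let $c_1,c_2,c_3$ be sufficiently large constants, chosen in this order and depending only on $\alpha$. Set
\[
 s_0=\kappa(c_1\ell)^{1/\alpha},\qquad K=(c_3\ell)^{4/(4\alpha-1)},\qquad\Theta=m\kappa K/\delta,\qquad\xi=\Theta^{-c_2}.
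\]
Let $J$ be the smallest integer with $K^{J/2}>4m$. Then $J=O(\ell)$ and $K^J\le16m^2K$. By Lemma~\ref{lem:scores}\,(ii), the quantities $\|\bB\|_2$, $\rho_J^{-1}$, $|z_J|$, and $M$ are all at most $\Theta^{O(1)}$, with an exponent that does not depend on $c_2$ or $c_3$.

\emph{Sampling.} Obtain $S_{j+1}$ by keeping each element of $S_j$ independently with probability $K^{-\alpha}$. Let $\bm y_i=\bR_j^{-1}\bL\bm e_i$. The matrix in~\eqref{eq:goodsample} equals $\sum_i(\rho_j^{-1}\bm1_{i\in S_j}-1)\bm y_i\bm y_i^T$. We have $\sum_i\bm y_i\bm y_i^T\preceq\bI$, and Lemma~\ref{lem:scores}\,(iii) gives
\[
 \|\bm y_i\|_2^2=\tau_i(|\bB|,|z_j|)\le\rho_jv,\qquad v=\frac2{(1-2\alpha)c_1\ell}.
\]
Thus~\eqref{eq:bernstein} applies with this $v$. For large $c_1$, condition~\eqref{eq:goodsample} holds for all $j\le J$ with probability at least $1-\delta/4$.

Let $m_j$ be the number of nonzero off-diagonal entries of $\bB_j$, and let $w=K^{2\alpha}/2$. Since $\mathbb Em_j\le\rho_j^2m$, Markov's inequality shows that
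\begin{equation}\label{eq:work}
 \sum_{j=0}^Jw^jm_j\le4m
\end{equation}
holds with probability at least $1/2$. We resample until~\eqref{eq:work} holds, giving up after $\lceil\log_2(2/\delta)\rceil$ attempts. Conditioning on~\eqref{eq:work} at most doubles the probability that~\eqref{eq:goodsample} fails. Hence both conditions hold with probability at least $1-\delta$, and the construction takes $\Ot(m)$ operations. Because $w\ge\sqrt K$, inequality~\eqref{eq:work} forces $m_J=0$.

\emph{Recursion.} Let $S_j'\subseteq S_j$ consist of the indices whose row in $\bB_j$ has a nonzero off-diagonal entry, and let $\bB_j'$ be the corresponding principal submatrix of $\bB_j$. Then $|S_j'|\le m_j$, and $\bB_j$ is the direct sum of $\bB_j'$ and a diagonal matrix. The matrices $\bP_j$ and $\bQ_j$ split in the same way. We write $\bP$ and $\bQ$ for their blocks on $S_j'$. The principal submatrix of $\bB_{j+1}$ on $S_{j+1}\cap S_j'$ is the direct sum of $\bB_{j+1}'$ and a diagonal matrix. Applying $\bP$ therefore takes $O(m_j)$ operations and one solve with $\bB_{j+1}'+z_{j+1}\bI$.

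By backward induction, we construct implicit matrices $\bZ_j$ with
\[
 \|\bZ_j-z_j(\bB_j'+z_j\bI)^{-1}\|_2\le\xi .
\]
For $j=J$ there is nothing to do, because $S_J'$ is empty. Given $\bZ_{j+1}$, let $\widetilde\bP$ be the approximation of $\bP$ that uses $\bZ_{j+1}/z_{j+1}$ for the solve, and let $\widetilde\bQ=\bI-\widetilde\bP(\bB_j'+z_{j+1}\bI)$. For large $c_2$,
\[
 \|\widetilde\bQ-\bQ\|_2\le\Theta^{O(1)}\xi\le1/(4M).
\]
By Lemma~\ref{lem:inner}, the vector norm $|\bm x|=\sup_{k\ge0}2^k\|\bQ^k\bm x\|_2$ satisfies $\|\bm x\|_2\le|\bm x|\le M\|\bm x\|_2$ and $|\bQ\bm x|\le|\bm x|/2$. It follows that $|\widetilde\bQ\bm x|\le\frac34|\bm x|$, and hence $\|\widetilde\bQ^k\|_2\le M(3/4)^k$. Starting from zero, $k$ steps of the iteration
\[
 \bm x\leftarrow\bm x+\widetilde\bP\big(\bm b-(\bB_j'+z_{j+1}\bI)\bm x\big)
\]
return $(\bI-\widetilde\bQ^k)(\bB_j'+z_{j+1}\bI)^{-1}\bm b$. With $k=O(\log\Theta)$ steps we thus approximate $z_{j+1}(\bB_j'+z_{j+1}\bI)^{-1}$ as accurately as Lemma~\ref{lem:shift} requires for $q=K$. That lemma yields $\bZ_j$. In particular, errors do not accumulate across levels.

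\emph{Cost.} One application of $\bZ_j$ uses at most $a=O(\sqrt K\log^2\Theta)$ applications of $\bZ_{j+1}$ and $O(am_j)$ further operations. We have $\log\Theta=O(\ell+\log c_3)$ and $w=\frac12\sqrt K(c_3\ell)^2$, so $a\le w$ for large $c_3$. By~\eqref{eq:work}, applying $\bZ_0$ takes $O(a\sum_ja^jm_j)=O(am)=\Ot(m)$ operations.

Together with the exact inverse of the diagonal part, $\bZ_0$ approximates $z_0(\bB+z_0\bI)^{-1}$ to within $\xi$. A last application of Lemma~\ref{lem:shift}, with $s=1$, $q=s_0$, and accuracy $\delta$, is admissible for large $c_2$. It gives $\zeta\bZ$ at the cost of $O(\sqrt{s_0}\,\ell)=\Ot(\sqrt\kappa)$ applications of $\bZ_0$.
\end{proof}

\subsection{Bounds for the diagonal perturbation}

\begin{theorem}\label{thm:diag}
Under Setting~\ref{setting}, Algorithm~\ref{alg:fundiag} can be carried out with $\Ot(m)$ operations so that, with probability at least $1-\delta$, its output has the following properties.
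\begin{enumerate}
 \item[(i)] The $k$th largest diagonal entry of $\bD$ is at most $\gamma\blam_k$, for $k=1,\ldots,n$.
 \item[(ii)] For every $r>0$, the matrix $\bB(\bD+r\bI,r)^\nu$ is $(60^{1/\alpha}\mu)$-flat, where $\mu=512^{1/\alpha}/\gamma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:resolvent}
Suppose that property \emph{(ii)} holds and let $r>0$. With $\Ot(m)$ operations one can construct a real symmetric implicit matrix $\bY$ that can be applied with $\Ot(m/\sqrt\gamma)$ operations and satisfies $\|\bY-r(\hA+r\bI)^{-1}\|_2\le\delta$ with probability at least $1-\delta$.
\end{corollary}
\begin{proof}
Insert the matrix $\bZ$ of Theorem~\ref{thm:solver} into~\eqref{eq:resolvent} and average the result with its transpose. Neither step increases the error.
\end{proof}

\subsubsection{Structural bounds}

Let $r_j=2^{-j}\tr(\bA)$ and $\bW_j$ be the values of $r$ and $\bW$ after $j$ passes through the loop, for $0\le j\le j_*$, where $j_*$ is the total number of passes. Let $\bC_j=\bB(\bW_j,r_j)^\nu$. An index that is removed when $\bC_j$ is tested has $\bD_{ii}=r_j$, and an index that is never removed has $\bD_{ii}=r_{j_*}$. Thus
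\begin{equation}\label{eq:Wj}
 (\bW_j)_{ii}=\max\{\bD_{ii},r_j\}.
\end{equation}

The first lemma shows that flatness is preserved. The point is that the scores of a frozen index can only decrease in later passes.

\begin{lemma}\label{lem:invariant}
The matrix $\bC_0$ is $\kappa_0$-flat. If $\bC_j$ is $\kappa_0$-flat and the estimates for $\bC_j$ satisfy~\eqref{eq:estimates}, then $\bC_{j+1}$ is $\kappa_0$-flat.
\end{lemma}
\begin{proof}
We have $\bC_0=\bA/\tr(\bA)$, so the first claim follows from Lemma~\ref{lem:scores}\,(ii). For the second claim, note that $\bW_{j+1}\preceq\bW_j$ and $r_{j+1}\bW_{j+1}^{-1}\preceq r_j\bW_j^{-1}$. Hence Lemma~\ref{lem:compare} applies with $a=1$. If $i$ has been removed in this pass or earlier, its weight does not change, and $\tau_i(\bC_{j+1},s)\le\tau_i(\bC_j,s)\le(\kappa_0/s)^\alpha$.

Otherwise, \eqref{eq:estimates} gives $u_i(\bC_j,s)\le3(\mu/s)^\alpha$ for $s\in\mathcal S$. By monotonicity in $s$,
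\[
 u_i(\bC_j,y)\le5(\mu/y)^\alpha
\]
for $\mu\le y\le s_{\max}$. This bound is trivial for $y\le\mu$. It also holds for $y\ge s_{\max}$, because $s_{\max}\ge\|\bC_j\|_2^2$ by Lemma~\ref{lem:scores}\,(ii), so that $u_i(\bC_j,y)\le\|\bC_j\|_2^2/y^2\le1/y$. Lemma~\ref{lem:scores}\,(i) now gives $\tau_i(\bC_j,s)\le10(\mu/s)^\alpha$ for all $s>0$. The weight of $i$ is halved, so $\tau_i(\bC_{j+1},s)\le20(\mu/s)^\alpha=(\kappa_0/s)^\alpha$.
\end{proof}

The second lemma shows that few indices are frozen early.

\begin{lemma}\label{lem:count}
Suppose that the estimates for $\bC_j$ satisfy~\eqref{eq:estimates} and that $r_j\ge8\lambda_k/\mu$ for some $k$. Then at most $80k\big(\blam_k/(\mu r_j)\big)^\alpha$ indices are removed when $\bC_j$ is tested.
\end{lemma}
\begin{proof}
Let $\bA_k$ be a best rank-$k$ approximation of $\bA$ and set $\bC'=\bW_j^{-1/2}\bA_k\bW_j^{-1/2}$. From $\bA(\bW_j,r_j)\preceq\bA\preceq\bA_k+\lambda_k\bI$ and $\bW_j\succeq r_j\bI$ we obtain $\bC_j\preceq\bC'+(\mu/8)\bI$. The function $x/(x+s)$ is operator monotone and has Lipschitz constant $1/s$ on $[0,\infty)$. Therefore, for $s\ge\mu$,
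\[
 \tau_i(\bC_j,s)\le\tau_i(\bC',s)+\frac\mu{8s}\le\tau_i(\bC',s)+\frac18(\mu/s)^\alpha .
\]
If $i$ is removed, then~\eqref{eq:estimates} gives $\tau_i(\bC_j,s)\ge u_i(\bC_j,s)>\frac14(\mu/s)^\alpha$ for some $s\in\mathcal S$. For this $s$ we get $\tau_i(\bC',s)>\frac18(\mu/s)^\alpha$.

The matrix $\bC'$ has rank at most $k$, and its $l$th largest eigenvalue is at most $\lambda_l/r_j$. The number of removed indices is thus at most
\[
 8\sum_{s\in\mathcal S}(s/\mu)^\alpha\sum_{i=1}^n\tau_i(\bC',s)\le8\mu^{-\alpha}\sum_{l=1}^k\sum_{s\in\mathcal S}s^\alpha\min\Big\{1,\frac{\lambda_l}{r_js}\Big\}.
\]
Splitting the inner sum at $s=x:=\lambda_l/r_j$ gives two geometric series. Their total is at most $x^\alpha\big((1-2^{-\alpha})^{-1}+(1-2^{\alpha-1})^{-1}\big)\le10x^\alpha$, which proves the claim.
\end{proof}

\subsubsection{Probabilistic bounds}

\begin{proof}[Proof of Theorem~\ref{thm:diag}]
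Both $j_*$ and $|\mathcal S|$ are $O(\log(n/\gamma))$. Suppose that $\bC_j$ is $\kappa_0$-flat and let $s\in\mathcal S$. Then $\bC_j/s$ is $20^{1/\alpha}$-flat. By Theorem~\ref{thm:solver} and~\eqref{eq:realpart}, we obtain a real implicit matrix $\bM$ with $\|\bM-\bC_j(\bC_j+s\bI)^{-1}\|_2\le\theta/6$ that can be applied with $\Ot(m)$ operations. The squared norm of its $i$th row differs from $u_i(\bC_j,s)$ by at most $\theta/2$.

Draw an $n\times q$ standard Gaussian matrix $\bm\Omega$ and set $\widetilde u_i(s)=\|\bm e_i^T\bM\bm\Omega\|_2^2/q$. This is the squared row norm multiplied by a $\chi_q^2/q$ variable. For $q=O(\log(n/(\gamma\delta)))$, these factors lie in $[1/2,2]$ for all $i$, $j$, and $s$ with probability at least $1-\delta/2$, and then~\eqref{eq:estimates} holds. We use fresh randomness in every pass and allot a total failure probability of $\delta/2$ to the solvers. By Lemma~\ref{lem:invariant} and induction, with probability at least $1-\delta$ all estimates satisfy~\eqref{eq:estimates} and all $\bC_j$ are $\kappa_0$-flat. The total cost is $\Ot(m)$.

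(i) Since $\tr(\bA)\le n\lambda_1$ and $\blam_n\ge n^{-1/\alpha}\lambda_1$, we have
\begin{equation}\label{eq:floor}
 \tr(\bA)/n^5\le\blam_n .
\end{equation}
Hence indices that are never removed have $\bD_{ii}\le\blam_n/\mu\le\gamma\blam_k$. If $r_j>\gamma\blam_k=512^{1/\alpha}\blam_k/\mu$, then Lemma~\ref{lem:count} applies. Summing over these $j$, the number of indices with $\bD_{ii}>\gamma\blam_k$ is at most
\[
 \frac{80k}{512\,(1-2^{-\alpha})}<k .
\]

(ii) Let $\bW=\bD+r\bI$. If $r\ge r_0$, then $\|\bB(\bW,r)^\nu\|_2\le1$ and we are done. Otherwise, let $j\le j_*$ be the smallest index with $r_j\le r$, or $j=j_*$ if there is none. In both cases $r\le2r_j$, and~\eqref{eq:Wj} gives $\bW_j\preceq\bW\preceq3\bW_j$. Thus $r\bW^{-1}\preceq2r_j\bW_j^{-1}$. Lemma~\ref{lem:compare} with $a=3$ bounds the scores of $\bB(\bW,r)^\nu$ by $3(\kappa_0/s)^\alpha=60(\mu/s)^\alpha$.
\end{proof}

\subsection{Error bounds in unitarily invariant norms}

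\begin{theorem}\label{thm:main}
Under Setting~\ref{setting}, let $\eta\in(0,1/2]$. With $\Ot(m)$ operations one can construct a symmetric implicit matrix $\bF$ such that, with probability at least $1-\delta$,
\[
 \|f(\bA)-\bF\|\le C\big(\eta\|f(\bA)\|+\|f(\gamma\bLam)\|\big)
\]
holds for all unitarily invariant norms, with an absolute constant $C$. Applying $\bF$ takes $\Ot(m/\sqrt\gamma)$ operations if $\nu=1$, and $\Ot(m/\sqrt{\gamma\eta})$ operations if $\nu=2$.
\end{theorem}

Choosing $\alpha<\beta$, and taking $\eta$ and $\gamma^\beta$ to be small multiples of $\eps$, Lemma~\ref{lem:hardy} turns this into a relative error bound.

\begin{corollary}\label{cor:relative}
Suppose in addition that $f(x)/x^\beta$ is nondecreasing for a fixed $\beta>1/4$, and let $\eps\in(0,1/2]$. Then $\|f(\bA)-\bF\|\le\eps\|f(\bA)\|$ can be achieved for all unitarily invariant norms with probability at least $1-\delta$. Constructing $\bF$ takes $\Ot(m)$ operations. Applying it takes $\Ot(m\eps^{-1/(2\beta)})$ operations if $\nu=1$, and $\Ot(m\eps^{-(1+\beta)/(2\beta)})$ operations if $\nu=2$.
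\end{corollary}

For $\bH$ as in~\eqref{eq:dilation}, we have $\|f(\bA)\|_{(k)}\le2\|f(\bX^T\bX)\|_{(k)}$. The trailing block of $\bF$ therefore approximates $f(\bX^T\bX)$ with relative error $2\eps$.

\subsubsection{Rational approximation}

\begin{lemma}\label{lem:rational}
Suppose that the output of Algorithm~\ref{alg:fundiag} has property \emph{(ii)} of Theorem~\ref{thm:diag}. Let $\eta\in(0,1/2]$ and $a_0=\gamma\tr(\bA)/n^5$. With $\Ot(m)$ operations one can construct a symmetric implicit matrix $\hF$ that can be applied with $\Ot(m/\sqrt\gamma)$ operations and satisfies, with probability at least $1-\delta$,
\[
 (1-\eta)f(\hA)-3f(a_0)\bI\preceq\hF\preceq(1+\eta)f(\hA)+3f(a_0)\bI .
\]
\end{lemma}
\begin{proof}
Since $\bD\preceq\tr(\bA)\bI$, we have $\|\hA\|_2\le4\tr(\bA)$. Let $a_j=2^ja_0$, let $L$ be minimal with $a_L\ge8\tr(\bA)/\eta$, and let $q=\lceil\log_2(2/\eta)\rceil$. With $y_j=a_j/(x+a_j)$, define
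\begin{equation}\label{eq:rational}
 \widetilde f(x)=b_{a_L}x+\sum_{j=1}^L\sum_{l=0}^{q-1}c_{a_j,l}(1-y_j)y_j^l .
\end{equation}
We compare this with~\eqref{eq:loewner} for $0\le x\le4\tr(\bA)$. For $s\in(a_{j-1},a_j]$,
\[
 \frac x{x+s}=(1-y_j)\sum_{l\ge0}(1-s/a_j)^ly_j^l ,
\]
and truncating after $q$ terms causes a relative error of at most $2^{-q}\le\eta/2$. For $s>a_L$, replacing $x/(x+s)$ by $x/s$ causes a relative error of $x/s\le\eta/2$. The range $s\le a_0$ contributes at most $\omega((0,a_0])\le2f(a_0)$. Hence $|\widetilde f(x)-f(x)|\le\eta f(x)+2f(a_0)$.

Define $\hF$ by substituting $\hA$ for $x$ in the first term of~\eqref{eq:rational} and $\bY_j$ for $y_j$, where $\bY_j$ is the matrix of Corollary~\ref{cor:resolvent} for $r=a_j$, computed with accuracy and failure probability $\xi\le1/q$. Concavity gives $c_{a_j,l}\le2^{1-l}f(a_j)\le2^{1-l+L}f(a_0)$. Therefore $\|\hF-\widetilde f(\hA)\|_2=O(L2^L\xi f(a_0))$. Since $2^L=O(n^5/(\gamma\eta))$, some $\xi$ with $\log(1/\xi)=O(\log(n/(\gamma\eta\delta)))$ makes this error at most $f(a_0)$ and the total failure probability at most $\delta$.
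\end{proof}

\subsubsection{Perturbation bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Fan's dominance theorem, it suffices to prove the bound for $\|\cdot\|=\|\cdot\|_{(k)}$ with $k\le n$. Put $e=\|f(\gamma\bLam)\|$. We run Algorithm~\ref{alg:fundiag} and apply Lemma~\ref{lem:rational} with parameter $\gamma$ if $\nu=1$, and with $\gamma\eta$ in place of $\gamma$ if $\nu=2$. Let $\bF$ be the leading $n\times n$ block of $\hF$. By~\eqref{eq:floor} we have $a_0\le\gamma\blam_n$, so Lemmas~\ref{lem:rational} and~\ref{lem:sandwich} give
\begin{equation}\label{eq:evalerror}
 \|\hF-f(\hA)\|\le2\eta\|f(\hA)\|+6e .
\end{equation}
For $\nu=1$, inequality~\eqref{eq:ando} and Theorem~\ref{thm:diag}\,(i) give $\|f(\hA)-f(\bA)\|\le\|f(\bD)\|\le e$. Together with~\eqref{eq:evalerror}, this proves the claim.

For $\nu=2$, let $\bA_0=\diag(\bA,\bm0)$ and $\bm\Delta=\hH-\diag(\bH,\bm0)$. Then $\bE=\bm\Delta^2/\eta=\diag(\bD,\bD)/\eta$ satisfies $\|f(\bE)\|\le2e$. For symmetric $\bM,\bN$ we have $(\bM+\bN)^2\preceq(1+\eta)(\bM^2+\bN^2/\eta)$, and hence
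\[
 \hA\preceq(1+\eta)(\bA_0+\bE),\qquad\bA_0\preceq(1+\eta)(\hA+\bE).
\]
Operator monotonicity and $f((1+\eta)x)\le(1+\eta)f(x)$ yield $-\bV\preceq f(\hA)-f(\bA_0)\preceq\bU$ with the SPSD matrices
\begin{align*}
 \bU&=\eta f(\bA_0)+(1+\eta)\big(f(\bA_0+\bE)-f(\bA_0)\big),\\
 \bV&=\eta f(\hA)+(1+\eta)\big(f(\hA+\bE)-f(\hA)\big).
\end{align*}
By~\eqref{eq:ando}, $\|\bU\|\le\eta\|f(\bA)\|+4e$. This implies $\|f(\hA)\|\le2\|f(\bA)\|+4e$, and in turn $\|\bV\|\le2\eta\|f(\bA)\|+8e$. Lemma~\ref{lem:sandwich} gives $\|f(\hA)-f(\bA_0)\|\le3\eta\|f(\bA)\|+12e$. Adding~\eqref{eq:evalerror} and passing to the leading block, which does not increase the norm, completes the proof.
\end{proof}

\section{Application to trace and norm estimation}

We combine funDiag with Hutch++~\cite[Theorem 1.1]{hutchpp}. For an SPSD matrix of order $n$, Hutch++ returns the trace with relative error $\eps$ and probability at least $1-\delta$, using $q=O(\eps^{-1}\log(1/\delta))$ mvps and $O(nq^2)$ further operations. In this section $\eps\in(0,1/4]$, and $\bX$ is a real matrix without zero rows or columns. For $\bH$ as in~\eqref{eq:dilation} we then have $m=O(\nnz(\bX))$.

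\subsection{Traces and Schatten norms}

\begin{theorem}\label{thm:trace}
Each of the following holds with probability at least $1-\delta$.
\begin{enumerate}
 \item[(i)] Under Setting~\ref{setting} with $\nu=1$, one can estimate $\tr(f(\bA))$ with error $O\big(\eps\tr(f(\bA))+\tr(f(\gamma\bLam))\big)$ using $\Ot(m/(\eps\sqrt\gamma)+n/\eps^2)$ operations.
 \item[(ii)] For fixed $p\in(1/2,1]$, one can estimate $\sum_k\sigma_k(\bX)^p$ with relative error $\eps$ using $\Ot(\nnz(\bX)\eps^{-1-1/p})$ operations. In particular, the nuclear norm takes $\Ot(\nnz(\bX)/\eps^2)$ operations.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:rational} with $\eta=\eps$. The matrix $\hF+3f(a_0)\bI$ is SPSD. Its trace differs from $\tr(f(\hA))$ by at most $\eps\tr(f(\hA))+12nf(a_0)$, and $nf(a_0)\le\tr(f(\gamma\bLam))$ by~\eqref{eq:floor}. We estimate this trace with Hutch++, at a cost of $\Ot(m/(\eps\sqrt\gamma)+n/\eps^2)$ operations. It remains to compare $\tr(f(\hA))$ with $\tr(f(\bA))$.

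(i) By~\eqref{eq:ando}, the difference is at most $\tr(f(\bD))\le\tr(f(\gamma\bLam))$.

(ii) Take $\bH$ as in~\eqref{eq:dilation}, $f(x)=x^{p/2}$, and $1/4<\alpha<p/2$. Then $\tr(f(\bA))=2\sum_k\sigma_k(\bX)^p$. By Rotfel'd's theorem~\cite[Theorem IV.2.14]{bhatia}, the map $\bM\mapsto\sum_k\sigma_k(\bM)^p$ is subadditive for $p\le1$. Applied to $\hH=\diag(\bH,\bm0)+\bm\Delta$, it gives
\[
 |\tr(f(\hA))-\tr(f(\bA))|\le2\tr(\bD^{p/2})\le2\tr(f(\gamma\bLam)).
\]
By Lemma~\ref{lem:hardy}, $\tr(f(\gamma\bLam))=O(\gamma^{p/2}\tr(f(\bA)))$. Choose $\gamma=\eps^{2/p}$ and rescale $\eps$ by a constant.
\end{proof}

By Lemma~\ref{lem:hardy}, part (i) gives $\tr(\bA^{1/2})$ with relative error $\eps$ in $\Ot(m/\eps^2)$ operations. It also applies to $\log\det(\bI+\bA)$ and to the effective dimension $\tr(\bA(\bA+\bI)^{-1})$. Both functions are bounded by $x^\beta/\beta$ for $1/4<\beta\le1$, so $\tr(f(\gamma\bLam))=O(\gamma^\beta\tr(\bA^\beta))$. Given an upper bound $\bar\kappa\ge1$ on $(\tr(\bA^\beta)/n)^{1/\beta}$, the choice $\gamma=\eps^{1/\beta}/\bar\kappa$ yields an error of $O(\eps\tr(f(\bA))+\eps n)$. For fixed $\eps$, the cost is $\Ot(m\sqrt{\bar\kappa})$. The usual bound for polynomial methods has $\|\bA\|_2$ in place of $\bar\kappa$, and $\|\bA\|_2$ can exceed the power mean by a factor $n^{1/\beta}$.

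\subsection{All unitarily invariant norms}\label{sec:allnorms}

\begin{theorem}\label{thm:allnorms}
With $\Ot(\nnz(\bX)/\eps^4)$ operations one can compute a nonnegative diagonal matrix $\widehat{\bm\Sigma}$ of the same size as $\bX$ such that, with probability at least $1-\delta$,
\[
 (1-\eps)\|\bX\|\le\|\widehat{\bm\Sigma}\|\le(1+\eps)\|\bX\|
\]
holds for all unitarily invariant norms simultaneously.
\end{theorem}
\begin{proof}
It suffices to obtain relative error $O(\eps)$ for the norms $\|\cdot\|_{(k)}$. Take $\bH$ as in~\eqref{eq:dilation}, so that $\|\bH\|_{(2k)}=2\|\bX\|_{(k)}$. Run Algorithm~\ref{alg:fundiag} with $\alpha=1/3$ and $\gamma=\eps^2$. By Theorem~\ref{thm:diag}\,(i) and Lemma~\ref{lem:hardy} for $f(x)=\sqrt x$,
\begin{equation}\label{eq:kyfan}
 \big|\|\hH\|_{(k)}-\|\bH\|_{(k)}\big|\le2\|\bD^{1/2}\|_{(k)}=O(\eps)\|\bH\|_{(k)},\qquad k\le n .
\end{equation}
Let $N(t)$ count the singular values of $\hH$ that are at least $t$. Then $\|\hH\|_{(k)}=\int_0^\infty\min\{N(t),k\}\,dt$. We estimate $N$ on the grid $t_l=(1+\eps)^l\eps\|\bH\|_F/n$, $l\ge0$, up to the first point that exceeds $2\|\bH\|_F\ge\|\hH\|_2$.

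Fix a grid point $t$ and let $\bY$ be the matrix of Corollary~\ref{cor:resolvent} for $r=t^2$, with accuracy at most $\eps/16$. The map $x\mapsto t^2/(x^2+t^2)$ takes values at most $1/2-\eps/4$ for $x\ge(1+\eps)t$, and values above $1/2$ for $0\le x<t$. Put $y_0=1/2-\eps/8$ and $h=\eps/16$. By Weyl's inequality, $\bY$ has at least $N((1+\eps)t)$ eigenvalues in $[-1,y_0-h]$, at most $N(t)$ eigenvalues in $[-1,y_0+h]$, and none outside $[-1,2]$. With the Chebyshev polynomial $T_d$, define
\[
 \psi(y)=T_d\Big(1+\frac{h^2-(y-y_0)^2}9\Big)^2,\qquad\varphi(y)=\int_y^2\psi\Big/\int_{-1}^2\psi .
\]
On $[-1,2]$ we have $\psi\le1$ for $|y-y_0|\ge h$, and $\psi\ge\frac14e^{cdh}$ for $|y-y_0|\le h/2$, with an absolute constant $c>0$. Thus $0\le\varphi\le1$ on $[-1,2]$. For some $d=O(\eps^{-1}\log(n/\eps))$, the polynomial $\varphi$ is within $1/(40n)$ of $1$ on $[-1,y_0-h]$ and within $1/(40n)$ of $0$ on $[y_0+h,2]$. Since $\bY$ has order $2n$,
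\[
 N((1+\eps)t)-\tfrac1{20}\le\tr(\varphi(\bY))\le N(t)+\tfrac1{20}.
\]
Estimate this trace by Hutch++ and round to the nearest integer. The result $\widehat N_l$ for $t=t_l$ satisfies
\[
 (1-3\eps)N((1+\eps)t_l)\le\widehat N_l\le(1+3\eps)N(t_l).
\]
Indeed, before rounding the estimate is at most $(1+\eps)N(t_l)+0.1$. If $\eps N(t_l)<0.4$, then rounding gives at most $N(t_l)$. Otherwise it gives at most $(1+\eps)N(t_l)+0.6\le(1+3\eps)N(t_l)$. The lower bound is obtained in the same way.

Let $\widehat N(t)=\max\{\widehat N_l:t_l\ge t\}$, and let $x_k=\max\{t:\widehat N(t)\ge k\}$, where the maximum of the empty set is zero. We have $\widehat N(t)\le(1+3\eps)N(t)$ for all $t>0$, and $\widehat N(t)\ge(1-3\eps)N((1+\eps)^2t)$ for $t\ge t_0$. Therefore $x_1+\cdots+x_k=\int_0^\infty\min\{\widehat N(t),k\}\,dt$ satisfies
\[
 \frac{1-3\eps}{(1+\eps)^2}\|\hH\|_{(k)}-kt_0\le x_1+\cdots+x_k\le(1+3\eps)\|\hH\|_{(k)} .
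\]
For $k\le n$ we have $kt_0\le\eps(k/n)\|\bH\|_*\le\eps\|\bH\|_{(k)}$. By~\eqref{eq:kyfan}, the entries $\widehat{\bm\Sigma}_{kk}=(x_{2k-1}+x_{2k})/2$ have the required property.

There are $\Ot(1/\eps)$ grid points. Each needs $\Ot(1/\eps)$ mvps with $\varphi(\bY)$, each of these needs $\Ot(1/\eps)$ mvps with $\bY$, and an mvp with $\bY$ takes $\Ot(m/\eps)$ operations. A union bound over the grid completes the proof.
\end{proof}

\section{Conclusion}

Applying an operator monotone function to a diagonal perturbation of $\bA$, rather than to a low-rank approximation, removes the need for any assumption on the spectrum. With funDiag, the matrix square root, the nuclear norm, and all other unitarily invariant norms can be approximated at nearly the cost of reading the input. Our relative error bounds do not cover the powers $x^\beta$ with $\beta\le1/4$, and for the logarithm we only obtain a bound that depends on a power mean of the eigenvalues. We do not know whether the threshold $1/4$ can be lowered. A finite-precision analysis and a practical implementation also remain open.

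\begin{thebibliography}{99}
\bibitem{alaoui} A.~El Alaoui and M.~W. Mahoney, \emph{Fast randomized kernel ridge regression with statistical guarantees}, in Advances in Neural Information Processing Systems, 2015.
\bibitem{ando} T.~Ando, \emph{Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$}, Math. Z., 197 (1988), pp.~403--409.
\bibitem{bhatia} R.~Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{bcs} P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi, \emph{Algebraic Complexity Theory}, Springer, 1997.
\bibitem{cohen} M.~B. Cohen, Y.~T. Lee, C.~Musco, C.~Musco, R.~Peng, and A.~Sidford, \emph{Uniform sampling for matrix approximation}, in Innovations in Theoretical Computer Science, 2015.
\bibitem{cs} M.~J. Colbrook and G.~Stepaniants, \emph{Numerical linear algebra, explained: Twenty problem resolutions}, arXiv:2611.40370, 2026.
\bibitem{dmy} M.~Derezi\'nski, C.~Musco, and J.~Yang, \emph{Faster linear systems and matrix norm approximation via multi-level sketched preconditioning}, in ACM--SIAM Symposium on Discrete Algorithms, 2025.
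\bibitem{ds} M.~Derezi\'nski and A.~Sidford, \emph{Approaching optimality for solving dense linear systems with low-rank structure}, arXiv:2507.11724, 2025.
\bibitem{hlp} G.~H. Hardy, J.~E. Littlewood, and G.~P\'olya, \emph{Inequalities}, 2nd ed., Cambridge University Press, 1952.
\bibitem{kapralov} M.~Kapralov, Y.~T. Lee, C.~Musco, C.~Musco, and A.~Sidford, \emph{Single pass spectral sparsification in dynamic streams}, SIAM J. Comput., 46 (2017), pp.~456--477.
\bibitem{flex} M.~Madhavan, A.~Alexanderian, and A.~K. Saibaba, \emph{FlexTrace: Exchangeable randomized trace estimation for matrix functions}, arXiv:2603.05721, 2026.
\bibitem{hutchpp} R.~A. Meyer, C.~Musco, C.~Musco, and D.~P. Woodruff, \emph{Hutch++: Optimal stochastic trace estimation}, in Symposium on Simplicity in Algorithms, 2021, pp.~142--155.
\bibitem{mnsuw} C.~Musco, P.~Netrapalli, A.~Sidford, S.~Ubaru, and D.~P. Woodruff, \emph{Spectrum approximation beyond fast matrix multiplication: Algorithms and hardness}, in Innovations in Theoretical Computer Science, 2018. arXiv:1704.04163.
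\bibitem{pk} D.~Persson and D.~Kressner, \emph{Randomized low-rank approximation of monotone matrix functions}, SIAM J. Matrix Anal. Appl., 44 (2023), pp.~894--918.
\bibitem{pmm} D.~Persson, R.~A. Meyer, and C.~Musco, \emph{Algorithm-agnostic low-rank approximation of operator monotone matrix functions}, SIAM J. Matrix Anal. Appl., 46 (2025).
\bibitem{pleiss} G.~Pleiss, M.~Jankowiak, D.~Eriksson, A.~Damle, and J.~R. Gardner, \emph{Fast matrix square roots with applications to Gaussian processes and Bayesian optimization}, in Advances in Neural Information Processing Systems, 2020.
\bibitem{ss} D.~A. Spielman and N.~Srivastava, \emph{Graph sparsification by effective resistances}, SIAM J. Comput., 40 (2011), pp.~1913--1926.
\bibitem{tropp} J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math., 12 (2012), pp.~389--434.
\bibitem{ubaru} S.~Ubaru, J.~Chen, and Y.~Saad, \emph{Fast estimation of $\tr(f(A))$ via stochastic Lanczos quadrature}, SIAM J. Matrix Anal. Appl., 38 (2017), pp.~1075--1099.
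\end{thebibliography}

\begin{appendices}
\section{Proof of Lemma~\ref{lem:shift}}\label{app:shift}

Let $\bY=z'(\bM+z'\bI)^{-1}$ and $t=z/z'=q^{-1/\nu}\in(0,1)$. The matrix $\bY$ is normal. Its spectrum lies in a set $\Sigma$, which is the interval $[0,1]$ if $\nu=1$ and the closed unit disc if $\nu=2$. From $\bM+z\bI=(\bM+z'\bI)(\bI-(1-t)\bY)$ we obtain
\[
 z(\bM+z\bI)^{-1}=g(\bY),\qquad g(y)=\frac{ty}{1-(1-t)y},
\]
and $|g|\le1$ on $\Sigma$. Define the residual polynomial
\[
 R(y)=\frac{T_d(2y-1)}{T_d\big(\frac{1+t}{1-t}\big)}\quad(\nu=1),\qquad R(y)=\big((1-t)y\big)^d\quad(\nu=2).
\]
On $\Sigma$ we have $|R|\le2(1+2\sqrt t)^{-d}$ in the first case and $|R|\le(1-t)^d$ in the second. In both cases, $|R|\le\xi/2$ for some $d=O(\sqrt q\log(1/\xi))$. Since $R(1/(1-t))=1$, the function $\varphi=g\cdot(1-R)$ is a polynomial of degree at most $d$. It satisfies $|\varphi|\le2$ on $\Sigma$ and $\|\varphi(\bY)-g(\bY)\|_2\le\xi/2$. The vector $\varphi(\widetilde\bY)\bm b$ is the result of $d$ steps of the Chebyshev iteration ($\nu=1$) or the Richardson iteration ($\nu=2$) for $(\bI-(1-t)\widetilde\bY)\bm x=t\widetilde\bY\bm b$, started at zero. This gives the stated cost.

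It remains to bound $\varphi(\widetilde\bY)-\varphi(\bY)$. Let $\Gamma$ be the curve of points at distance $d^{-2}$ from $\Sigma$. It lies in a Bernstein ellipse of $[0,1]$, respectively a disc, with parameter $\varrho=1+O(1/d)$. The maximum principle then gives $|\varphi|\le2\varrho^d=O(1)$ on $\Gamma$. Suppose that $\|\widetilde\bY-\bY\|_2\le d^{-2}/2$. Because $\bY$ is normal, $\Gamma$ encloses the spectrum of $\widetilde\bY$, and the resolvents of $\bY$ and $\widetilde\bY$ on $\Gamma$ have norm at most $d^2$ and $2d^2$. Hence
\[
 \varphi(\widetilde\bY)-\varphi(\bY)=\frac1{2\pi\iu}\oint_\Gamma\varphi(y)(y\bI-\widetilde\bY)^{-1}(\widetilde\bY-\bY)(y\bI-\bY)^{-1}\,dy
\]
has norm $O(d^4\|\widetilde\bY-\bY\|_2)$. This is at most $\xi/2$ if the constant $c$ is small enough. \qed
\end{appendices}

\end{document}
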